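# Nearly Free Cayley Graphs in Powers of Nonamenable Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thom proved that every nonamenable group has Cayley graphs of arbitrarily small spectral radius. Gerasimova, Gruber, Monod, and Thom then found a nonamenable group in which the optimal rate, that of free groups, cannot be approached. We show that this obstruction disappears in direct powers. For every nonamenable group $G$ there is a constant $r$ such that $G^n$ has Cayley graphs, of degree exponential in $n$, that become forests after deleting at most $r$ edges at each vertex. Consequently, many groups without free subgroups, such as Monod's groups of piecewise projective homeomorphisms, have Cayley graphs that are Ramanujan up to a bounded additive error. We also prove that the Littlewood exponent of $G^n$ grows at least linearly in $n$.

## 1. Introduction

All groups are discrete, and $G$ always denotes a nonamenable group. A **connection set** in a group $\Gamma$ is a finite set $A=A^{-1}$ with $1\notin A$ and $|A|\geq2$. Its **Cayley graph** $\mathrm{Cay}(\Gamma,A)$ has vertex set $\Gamma$ and edges $\{g,ga\}$ for $g\in\Gamma$, $a\in A$. We do not require $A$ to generate $\Gamma$. Let $\|A\|$ be the norm of the adjacency operator on $\ell^2(\Gamma)$, so that the spectral radius of the simple random walk is $\|A\|/|A|$. If $|A|=d$, then
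$$2\sqrt{d-1}\leq\|A\|\leq d.$$
Kesten [Kes] showed that the upper bound is attained exactly when $A$ generates an amenable group. The lower bound is attained when the Cayley graph is a forest.

How close to the lower bound can a group without free subgroups get? Pak and Smirnova-Nagnibeda [PS] made the spectral radius small by allowing generators to repeat, and Thom [Tho] proved that in a nonamenable group it can be made arbitrarily small without repetitions. Gerasimova, Gruber, Monod, and Thom [GGMT] measured the corresponding isoperimetric rate by the **Littlewood exponent** $\mathrm{Lit}(\Gamma)\in[0,\infty]$, whose definition is recalled in §2.2. It exceeds $1$ exactly for nonamenable groups and is infinite for groups with nonabelian free subgroups. They also constructed a group with $1<\mathrm{Lit}<\infty$, so nonamenability alone does not give the behavior of a free group.

Their work leaves the following questions, which to our knowledge have remained open. The formulations are ours.

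**Question 1.1.** What is the best asymptotic behavior of $\|A\|$, and what is the Littlewood exponent, for the nonamenable groups of piecewise projective homeomorphisms of Monod [Mon] and Lodha–Moore [LM]?

**Question 1.2.** Can passing to a direct power increase the Littlewood exponent? Must the exponent of $G^n$ tend to infinity?

We answer both. The first is covered by a general statement.

**Theorem 1.3.** *Suppose that $\Gamma$ contains a copy of $G^n$ for every $n$. Then $\mathrm{Lit}(\Gamma)=\infty$. Moreover, there are a constant $C$ and connection sets $A\subset\Gamma$ of arbitrarily large size $d$ such that:*

1. $\|A\|\leq2\sqrt{d-1}+C$;
2. $|YA|\geq(d-C)|Y|$ *for every finite $Y\subset\Gamma$.*

*If $\Gamma$ is finitely generated, then these sets can be chosen to generate $\Gamma$.*

The hypothesis holds for $\bigoplus_{\mathbb N}G$, for $G\wr\mathbb Z$, and for the groups in Question 1.1 (see §3.2). Thompson's group $F$ contains $F^n$ for every $n$. Hence, granted the recent preprint [Ope] proving that $F$ is nonamenable, Theorem 1.3 applies to $F$ as well. Nothing else in this article depends on that preprint.

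The second question is answered by an inequality.

**Theorem 1.4.** *For all $n\geq1$, we have $\mathrm{Lit}(G^{2n})-1\geq n\,(\mathrm{Lit}(G)-1)$.*

Unitarisable groups have exponent at most $2$ [BF, GGMT], so Theorem 1.4 shows in particular that some finite power of $G$ is not unitarisable. The closest earlier results of this kind are those of Epstein and Monod [EM] and Monod and Ozawa [MO], which use random forests. The latter concerns wreath products whose acting group is nonamenable. Here the nonamenability lies in the factors.

Our main result is a structural statement, from which Theorem 1.3 follows quickly. Call a connection set **$r$-treelike** if the edges of its Cayley graph can be partitioned into a forest and a graph of maximum degree at most $r$.

**Theorem 3.3.** *There is a constant $r=r(G)$ such that, for all $k\geq2$ and $n\geq r\ln k$, the group $G^n$ contains an $r$-treelike connection set of size $2k$.*

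The set is obtained by choosing $k$ random words of length $n$ over a fixed finite alphabet $S\subset G$. Every sufficiently large collection of these words is nearly equidistributed in most coordinates. A finite subgraph obstructing the conclusion would therefore project, in some coordinate, to a measure on $G$ that is almost invariant under all commutators, or under all squares, of elements of $S$. Nonamenability rules this out.

## 2. Preliminaries

### 2.1. Basic definitions and notation

We write $x(j)$ for the $j$-th coordinate of $x\in G^n$, and $[s,u]=sus^{-1}u^{-1}$. For $f\in\ell^1(G)$ and $g\in G$, let $(f\cdot g)(x)=f(xg^{-1})$. This is an isometric right action.

**Lemma 2.1.** *If a finite set $T\subset G$ generates a nonamenable subgroup, then there is $\kappa>0$ such that*
$$\sum_{g\in T}\|f\cdot g-f\|_1\geq\kappa\|f\|_1\qquad\text{for all nonnegative }f\in\ell^1(G).$$

*Proof.* For $f$ supported on $\langle T\rangle$, this is the negation of Reiter's criterion. In general, sum over the left cosets of $\langle T\rangle$. ∎

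### 2.2. The Littlewood exponent

Let $T_1(\Gamma)$ consist of the functions $f\colon\Gamma\to\mathbb C$ that admit a decomposition $f(x^{-1}y)=f_1(x,y)+f_2(x,y)$ with
$$\sup_x\sum_y|f_1(x,y)|<\infty\qquad\text{and}\qquad\sup_y\sum_x|f_2(x,y)|<\infty.$$
Following [GGMT], set $\mathrm{Lit}(\Gamma)=\inf\{p>0:T_1(\Gamma)\subseteq\ell^p(\Gamma)\}$. We use one result from that paper: *$\mathrm{Lit}(G)>1$ for every nonamenable group $G$.*

Say that $A\subseteq\Gamma$ is **$r$-split** if the pairs $(x,y)$ with $x^{-1}y\in A$ can be divided into two kinds so that:

- each $x$ is the first entry of at most $r$ pairs of the first kind;
- each $y$ is the second entry of at most $r$ pairs of the second kind.

The next proposition is a form of the isoperimetric description of the exponent in [GGMT]. We include a proof.

**Proposition 2.2.** *Let $p>1$.*

1. *If there are arbitrarily large finite sets $A\subset\Gamma$ that are $|A|^{1/p}$-split, then $\mathrm{Lit}(\Gamma)\geq p$.*
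2. *If $\mathrm{Lit}(\Gamma)>p$, then such sets exist.*

*Proof.* (1) Choose such sets with $|A_l|\geq2^{l^2}$. The function $f=\sum_l2^{-l}|A_l|^{-1/p}1_{A_l}$ belongs to $T_1(\Gamma)$. For $0<p'<p$, we have $\|f\|_{p'}\geq2^{-l}|A_l|^{1/p'-1/p}\to\infty$.

(2) Take $p<p'<\mathrm{Lit}(\Gamma)$ and $f\in T_1(\Gamma)\setminus\ell^{p'}(\Gamma)$, scaled so that both suprema above are at most $1$. The set $A_\tau=\{|f|>\tau\}$ is $(2/\tau)$-split, since each relevant pair satisfies $|f_1|>\tau/2$ or $|f_2|>\tau/2$. If $|A_\tau|<(2/\tau)^p$ for all small $\tau$, then the bounded function $f$ would lie in $\ell^{p'}$. So, for arbitrarily small $\tau$, we can take a subset of $A_\tau$ of size $\lceil(2/\tau)^p\rceil$. ∎

## 3. Main definitions and results

### 3.1. Treelike sets

We first record the consequences of being treelike.

**Proposition 3.1.** *Let $A\subset\Gamma$ be an $r$-treelike connection set of size $d$. Then:*

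1. $\|A\|\leq2\sqrt{d-1}+r$;
2. $|YA|\geq(d-r-1)|Y|$ *for every finite $Y\subset\Gamma$;*
3. *$A$ is $(r+1)$-split.*

*Proof.* Let $\Phi$ be the forest and $R$ the remaining graph.

(1) Each component of $\Phi$ embeds in the $d$-regular tree, so the adjacency operator of $\Phi$ has norm at most $2\sqrt{d-1}$. That of $R$ has norm at most $r$.

(2) Form the bipartite graph whose sides are disjoint copies of $Y$ and $YA$, joining $y$ to $z$ when $\{y,z\}\in\Phi$. It is a subgraph of the bipartite double cover of $\Phi$, and hence a forest. It has at least $(d-r)|Y|$ edges and $|Y|+|YA|$ vertices.

(3) Orient each component of $\Phi$ toward a root, and orient $R$ arbitrarily. All outdegrees are at most $r+1$. Declare $(x,y)$ to be of the first kind when its edge points from $x$ to $y$, and of the second kind otherwise. ∎

To recognize treelike sets, we use a light-edge argument from the theory of edge partitions of planar graphs; see He, Hou, Lih, Shao, Wang, and Zhu [HHL+]. An **$m$-core** is a nonempty finite graph of minimum degree at least $2$ in which every edge has an endpoint of degree at least $m$.

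**Proposition 3.2.** *If no subgraph of $\mathrm{Cay}(\Gamma,A)$ is an $m$-core, then $A$ is $m$-treelike.*

*Proof.* By compactness, it suffices to partition each finite subgraph $H$. We induct on the number of edges and discard isolated vertices.

If $H$ has a vertex of degree $1$, remove its edge, partition the rest, and add that edge to the forest. Otherwise, since $H$ is not an $m$-core, some edge has both endpoints of degree less than $m$. Remove it, partition the rest, and add it to the second graph. Only the degrees of its two endpoints change, and these remain below $m$. ∎

### 3.2. The main result

**Theorem 3.3.** *There is a constant $r=r(G)$ such that, for all $k\geq2$ and $n\geq r\ln k$, the group $G^n$ contains an $r$-treelike connection set of size $2k$.*

The error $r$ cannot be removed in general: a group whose Cayley graph is a forest of degree at least $3$ contains a nonabelian free subgroup.

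*Proof of Theorem 1.3.* A set that is $r$-treelike in a subgroup of $\Gamma$ is $r$-treelike in $\Gamma$, because the larger Cayley graph is a disjoint union of copies of the smaller one. So Theorem 3.3 gives arbitrarily large $r$-treelike sets in $\Gamma$. If $B$ is a fixed generating connection set and $A$ is $r$-treelike, then $A\cup B$ is $(r+|B|)$-treelike and generates $\Gamma$. Now apply Propositions 3.1 and 2.2(1). ∎

Let us verify the hypothesis of Theorem 1.3 when $\Gamma$ is the Lodha–Moore group or one of Monod's nonamenable groups. Such a group acts faithfully on $\mathbb R$ and contains $x\mapsto x+1$, and its elements are affine near $\pm\infty$. The compactly supported elements thus form a normal subgroup with solvable quotient. This subgroup is nonamenable, so it contains a finitely generated nonamenable subgroup $G$. Conjugates of $G$ by widely spaced integer translations have disjoint supports and generate copies of $G^n$.

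## 4. Proof of Theorem 3.3

### 4.1. The main lemmas

The commutator subgroup of $G$ is nonamenable, and amenability passes to directed unions. We can therefore choose a finite symmetric set $S_0\ni1$ whose commutators generate a nonamenable subgroup. Put $S=S_0S_0$ and $q=|S|$. Since
$$[s,u]=s^2(s^{-1}u)^2u^{-2},$$
each of the sets $\{[s,u]:s,u\in S\}$ and $\{s^2:s\in S\}$ generates a nonamenable subgroup. Let $\kappa\in(0,1]$ satisfy Lemma 2.1 for both, and define
$$\eta=\frac{\kappa}{30q^4},\qquad t=\left\lceil\frac{q^4}{\eta^2}\right\rceil,\qquad M=\left\lceil\frac{8t^2}{\eta}\right\rceil,\qquad m=12M+3.$$
These constants do not depend on $k$ or $n$.

For $\nu\colon S\times S\to\mathbb R$, let
$$D(\nu)=\sum_{s,s'\in S}\Big|\nu(s,s')-\frac1q\sum_{u\in S}\nu(u,s')\Big|.$$
This is a seminorm, and it is at most $2$ on probability distributions. It measures how far the first letter is from being uniform and independent of the second.

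Let $I=\{\pm1,\dots,\pm k\}$. Given words $w_1,\dots,w_k\in S^n\subset G^n$, set $w_{-i}=w_i^{-1}$ and $w_0=1$. For a distribution $\nu$ of pairs $(i,i')\in I\times(I\cup\{0\})$, let $\nu_j$ be the resulting distribution of $(w_i(j),w_{i'}(j))$. Call the family of words **balanced** if the following hold:

- **(B1)** The $2k$ words $w_i$, $i\in I$, are distinct.
- **(B2)** If $|i|\neq|i'|$ holds $\nu$-almost surely and each value of $i$ has probability at most $1/M$, then
$$\frac1n\sum_{j=1}^nD(\nu_j)\leq3\eta.$$

By (B1), $A=\{w_i:i\in I\}$ is a connection set of size $2k$.

**Lemma 4.1.** *If $k\geq2$ and $n\geq15t\eta^{-2}\ln k$, then a balanced family exists.*

**Lemma 4.2.** *The Cayley graph of a balanced family contains no $m$-core.*

Together with Proposition 3.2, these lemmas give Theorem 3.3 with $r=\max\{m,\lceil15t\eta^{-2}\rceil\}$.

### 4.2. Proof of Lemma 4.1

Choose all the letters of $w_1,\dots,w_k$ independently and uniformly from $S$. Call a sequence of pairs $(i_l,i'_l)_{l=1}^t$ in $I\times(I\cup\{0\})$ **admissible** if the numbers $|i_1|,\dots,|i_t|$ are distinct and none of them equals any $|i'_l|$. Let $e_j$ be the empirical distribution of the $t$ pairs $(w_{i_l}(j),w_{i'_l}(j))$.

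**Claim 4.3.** *With positive probability, (B1) holds and every admissible sequence satisfies $\frac1n\sum_jD(e_j)\leq2\eta$.*

*Proof.* Fix an admissible sequence and a coordinate $j$. Conditionally on the letters $w_{i'_l}(j)$, the letters $w_{i_l}(j)$ are independent and uniform, since $S$ is symmetric. The term of $D(e_j)$ indexed by $(s,s')$ is the absolute value of
$$\frac1t\sum_{l=1}^t\mathbf 1[w_{i'_l}(j)=s']\Big(\mathbf 1[w_{i_l}(j)=s]-\frac1q\Big).$$
This variable has mean zero and variance at most $1/t$. Hence $\mathbb E D(e_j)\leq q^2/\sqrt t\leq\eta$.

The variables $D(e_j)$ are independent and lie in $[0,2]$. By Hoeffding's inequality, their average exceeds $2\eta$ with probability at most $e^{-n\eta^2/2}$.

Some $s\in S$ satisfies $s\neq s^{-1}$, because the squares generate a nonamenable group. So, for distinct $i,i'\in I$,
$$\mathbb P[w_i=w_{i'}]\leq(1-1/q)^n\leq e^{-n\eta^2/2}.$$
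There are at most $(2k+1)^{2t}+4k^2\leq k^{7t}$ events to avoid, and $k^{7t}e^{-n\eta^2/2}<1$. ∎

Fix words as in the claim, and let $\nu$ satisfy the assumptions of (B2). Sample $t$ pairs independently from $\nu$. For $l\neq l'$, each of the events $|i_l|=|i_{l'}|$ and $|i_l|=|i'_{l'}|$ has probability at most $2/M$. The sample is therefore admissible except with probability at most $4t^2/M$.

Taking expectations over the sample, we have $\mathbb Ee_j=\nu_j$. By convexity of $D$,
$$\frac1n\sum_jD(\nu_j)\leq\mathbb E\,\frac1n\sum_jD(e_j)\leq2\eta+\frac{8t^2}{M}\leq3\eta.$$
This proves (B2) and completes the proof of Lemma 4.1.

### 4.3. Proof of Lemma 4.2

Suppose that $H\subseteq\mathrm{Cay}(G^n,A)$ is an $m$-core. A path $y,z,y'$ of length two determines distinct indices $i,i'\in I$ through
$$z=yw_i=y'w_{i'}.$$
Call the path **bent** if $|i|\neq|i'|$ and **straight** if $i'=-i$. The type does not depend on the direction of the path.

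**Claim 4.4.** *There is a nonempty family $\mathscr P$ of edge-disjoint paths of length two in $H$, all of one type, such that every end of a path in $\mathscr P$ is an end of at least $M$ paths in $\mathscr P$.*

*Proof.* Let $U$ be the set of vertices of degree at least $m$ in $H$, and let $E$ be the edge set of $H$. Then $|E|\geq m|U|/2$. Orient each edge away from an endpoint in $U$. At each vertex, group the incoming edges into pairs, leaving at most one unpaired.

At a vertex outside $U$, all edges are incoming and there are at least two of them, so at most a third are left unpaired. The total number of paired edges is thus at least
$$\tfrac23|E|-|U|\geq(m/3-1)|U|=4M|U|.$$
We obtain at least $2M|U|$ edge-disjoint paths with ends in $U$. Keep at least $M|U|$ of them, all of one type.

As long as some vertex is an end of at least one but fewer than $M$ remaining paths, delete those paths. This happens at most once per vertex of $U$, so fewer than $M|U|$ paths are deleted. The remaining family is as desired. ∎

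Choose a path from $\mathscr P$ and one of its two directions uniformly at random. This gives random variables $y,z,y',i,i'$ whose joint distribution is invariant under
$$(y,i)\longleftrightarrow(y',i').\tag{4.1}$$
Since the paths are edge-disjoint, conditionally on $y$ the index $i$ is uniform on a set of at least $M$ values.

Let $\nu^y$ be the conditional distribution, given $y$, of $(i,i')$ if the paths are bent, and of $(i,0)$ if they are straight. In either case (B2) applies to $\nu^y$. Averaging over $y$, we find a coordinate $j$ such that
$$\mathbb E\,D(\nu^y_j)\leq3\eta.$$
For $s,s'\in S$, define $p_{s,s'}\in\ell^1(G)$ by
$$p_{s,s'}(g)=\sum_{x\,:\,x(j)=g}\mathbb P[y=x]\,\nu^x_j(s,s').$$
These functions are nonnegative and have total mass $1$. The triangle inequality gives
$$\sum_{s,s'}\Big\|p_{s,s'}-\frac1q\sum_up_{u,s'}\Big\|_1\leq3\eta,$$
and consequently
$$\|p_{s,s'}-p_{u,s'}\|_1\leq3\eta\qquad\text{for all }s,u,s'\in S.\tag{4.2}$$

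**Bent paths.** Put $F_{s,s'}=p_{s,s'}\cdot s$, so that
$$F_{s,s'}(g)=\mathbb P[z(j)=g,\ w_i(j)=s,\ w_{i'}(j)=s'].$$
By (4.1), $F_{s,s'}=F_{s',s}$. By (4.2), $\|F_{s,s'}-F_{1,s'}\cdot s\|_1\leq3\eta$.

Let $f=F_{1,1}$. Applying the last estimate also to $F_{1,s'}=F_{s',1}$, we obtain
$$\|F_{s,s'}-f\cdot(s's)\|_1\leq6\eta.\tag{4.3}$$
Exchanging $s$ and $s'$ shows that $F_{s,s'}$ is also within $6\eta$ of $f\cdot(ss')$. Hence
$$\|f\cdot[s,s']-f\|_1=\|f\cdot(ss')-f\cdot(s's)\|_1\leq12\eta.$$
The functions $F_{s,s'}$ have total mass $1$, so (4.3) gives $\|f\|_1\geq q^{-2}-6\eta\geq1/(2q^2)$. Lemma 2.1 for the set of commutators now yields
$$\frac{\kappa}{2q^2}\leq12\eta q^2=\frac{2\kappa}{5q^2},$$
a contradiction.

**Straight paths.** Put $p_s=p_{s,1}$, so that $p_s(g)=\mathbb P[y(j)=g,\ w_i(j)=s]$. Here $y'=yw_i^2$ and $w_{i'}=w_i^{-1}$, so (4.1) implies
$$p_{s^{-1}}=p_s\cdot s^2.$$
Let $f=p_1$. By (4.2),
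$$\|f\cdot s^2-f\|_1\leq\|p_1-p_s\|_1+\|p_{s^{-1}}-p_1\|_1\leq6\eta.$$
Also $\|f\|_1\geq q^{-1}-3\eta\geq1/(2q)$. Lemma 2.1 for the set of squares gives $\kappa/(2q)\leq6\eta q$, which again contradicts the choice of $\eta$.

This proves Lemma 4.2, and with it Theorem 3.3.

## 5. Proof of Theorem 1.4

We now keep the number of coordinates fixed and let the alphabet grow. Fix $n$ and $1<p<\mathrm{Lit}(G)$. By Proposition 2.2(2), there are finite sets $S\subset G$ of arbitrarily large size $q$ that are $r$-split for $r=\lfloor q^{1/p}\rfloor$.

Given lists $L_1,\dots,L_{2n}\subseteq S$, say that a word $a\in S^{2n}$ **matches** them if $a(j)\in L_j$ for at least $n$ coordinates $j$. The following is the usual random construction of a list-recoverable code, in the terminology of Guruswami and Indyk [GI].

**Claim 5.1.** *Let $L=\lceil2nr\ln q\rceil+2$. For large $q$, there is $A\subseteq S^{2n}$ with*
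$$|A|\geq\frac{L}{2e^2}\Big(\frac q{4r}\Big)^n$$
*such that any lists of size at most $r$ are matched by at most $L$ words of $A$.*

*Proof.* It suffices to consider lists of size exactly $r$. There are at most $q^{2nr}$ choices of such lists, and each choice is matched by at most $W=(4rq)^n$ words.

Include each word in $A$ independently with probability $\beta=L/(e^2W)$, which is at most $1$ for large $q$. For fixed lists, the probability that at least $L$ matching words are included is at most
$$\binom WL\beta^L\leq\Big(\frac{eW\beta}{L}\Big)^L=e^{-L}.$$
So the condition on lists fails with probability at most $e^{-2}$.

The expected size of $A$ is $e^{-2}L(q/4r)^n$, which tends to infinity with $q$. By Chebyshev's inequality, $|A|$ is at least half of this with probability tending to $1$. ∎

**Claim 5.2.** *The set $A\subset G^{2n}$ is $L$-split.*

*Proof.* Let $x^{-1}y\in A$. Each coordinate pair $(x(j),y(j))$ has a kind, given by the splitting of $S$. Declare $(x,y)$ to be of the first kind if at least $n$ of its coordinate pairs are, and of the second kind otherwise.

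Fix $x$, and let $L_j$ consist of those $s\in S$ for which $(x(j),x(j)s)$ is of the first kind. Then $|L_j|\leq r$. Every pair $(x,y)$ of the first kind gives a word $x^{-1}y\in A$ matching these lists, so there are at most $L$ such pairs.

For fixed $y$, use instead the lists of those $s$ for which $(y(j)s^{-1},y(j))$ is of the second kind. A pair of the second kind has more than $n$ coordinates of that kind, so the same bound applies. ∎

As $q\to\infty$, we have $L=r^{1+o(1)}$ and $|A|\geq r^{1+n(p-1)-o(1)}$. Thus, whenever $1<p'<1+n(p-1)$, the group $G^{2n}$ contains arbitrarily large finite sets $A$ that are $|A|^{1/p'}$-split. Proposition 2.2(1) gives
$$\mathrm{Lit}(G^{2n})\geq1+n(p-1).$$
Letting $p$ increase to $\mathrm{Lit}(G)$ completes the proof.

For the group with $1<\mathrm{Lit}(G)<\infty$ constructed in [GGMT], we conclude that $\mathrm{Lit}(G^4)>\mathrm{Lit}(G)$. Our argument does not decide whether a single squaring always increases a finite exponent greater than $1$.
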